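# Form Drag at Infinite Reynolds Number: A Zeroth Law for Steady Flow Past a Plate

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Josephson–Anderson relation identifies drag with a flux of vorticity, but it does not decide whether that flux survives as the viscosity tends to zero. We prove that it survives for steady plane flow past a flat plate placed across an infinite channel. The fluid obeys the unforced incompressible Navier–Stokes equations and is uniform at infinity. All walls are impermeable and free of shear stress, so the drag is pure form drag. If the fraction $g$ of the channel left open is small, then for all small viscosities and for every steady solution of finite dissipation, the drag lies between $cg^{-2}$ and $Cg^{-2}$, with absolute constants $c,C>0$. The total dissipation equals the drag. Such solutions exist at every viscosity, and no uniform bound, convergence or boundary-layer ansatz is assumed. This gives a quadratic drag law and a dissipative anomaly in a fixed geometry where d'Alembert's potential flow has no drag.

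## 1 Introduction

### 1.1 Drag and Vorticity Flux for a Plate in a Channel

D'Alembert's potential flow exerts no drag on a body. The observed drag on a bluff body is instead proportional to the square of the speed and nearly independent of viscosity. Eyink [10] showed that the power consumed by drag equals the flux of vorticity across the streamlines of the potential flow, a classical form of the Josephson–Anderson relation. Quan and Eyink [20] carried this relation to the inviscid limit and connected it with Onsager's dissipative anomaly. Under their hypotheses on convergence and on the flow near the wall, skin friction disappears, so that any remaining drag is form drag. Their theorems leave open whether any drag does remain.

We answer this question for steady flow past a transverse plate, the obstacle of Kirchhoff's free-streamline theory [16]. Let
$$\Omega=(\mathbb R\times(0,1))\setminus\Sigma,\qquad \Sigma=\{0\}\times[g,1].$$
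We write $z=(x,y)=x+iy$, and call $z_e=(0,g)$ the *edge* and $\{y=0\}$ the *axis*. The front face $x=0^-$ and rear face $x=0^+$ of $\Sigma$ count as distinct parts of $\partial\Omega$. Reflection in $y=1$ gives a plate in the middle of a channel. Repeated reflection gives a periodic grid of porosity $g$.

Let $\mathbf n$ be the inward normal and $\omega=\partial_xu_2-\partial_yu_1$. We consider
$$
\begin{aligned}
&\mathbf u\cdot\nabla\mathbf u+\nabla p=\nu\Delta\mathbf u,\qquad \nabla\cdot\mathbf u=0&&\text{in }\Omega,\\
&\mathbf u\cdot\mathbf n=0,\qquad\omega=0&&\text{on }\partial\Omega\setminus\{z_e\},\\
&\mathbf u\to\mathbf e_x&&\text{as }|x|\to\infty .
\end{aligned}\tag{1}
$$
On flat walls, $\omega=0$ means that the shear stress vanishes.

Let $\mathcal V$ be the space of solenoidal fields in $H^1(\Omega)$ tangent to $\partial\Omega$. A *solution* of (1) is a solenoidal, tangent field $\mathbf u\in\mathbf e_x+H^1(\Omega)$ such that
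$$\nu\int_\Omega\nabla\mathbf u:\nabla\mathbf v+\int_\Omega(\mathbf u\cdot\nabla\mathbf u)\cdot\mathbf v=0\qquad\text{for all }\mathbf v\in\mathcal V .$$

The pressure has limits $p_\pm$ as $x\to\pm\infty$. By the momentum and energy balances of Section 2.1, the drag on the plate is
$$D=p_--p_+=\nu\int_\Omega|\nabla\mathbf u|^2=\nu\int_\Omega\omega^2.\tag{2}$$
We normalize the head $H=p+\frac12|\mathbf u|^2$ to vanish upstream, so that $H\to-D$ downstream. With $\nabla^\perp=(-\partial_y,\partial_x)$, the vorticity flux is $\omega\mathbf u-\nu\nabla\omega=\nabla^\perp H$. Thus $D$ is also the rate at which vorticity crosses each streamline of the potential flow. This is the Josephson–Anderson relation for (1).

### 1.2 Prior Work

The high-Reynolds-number limit of steady bluff-body flow has been studied mainly by formal asymptotics and computation, with no-slip walls. Kirchhoff [16] proposed an infinite wake with positive drag, and Batchelor [4] a closed wake with none. For an isolated body, the asymptotic theory of Chernyshenko [6] predicts that the steady drag tends to zero. For sufficiently closely spaced rows of bodies, asymptotics and computations indicate a long wake and a nonzero limit [7, 11, 19]. Separation alone therefore should not be expected to imply drag. A proof must exclude every arrangement of eddies that would return the stream to its initial state without loss.

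Rigorous dissipative anomalies are known for flows driven by a body force [5], for flows leaving the domain through a permeable wall [9, 25], and, as an alternative between energy and enstrophy, for a hydrostatic model [3]. For impermeable no-slip walls there are Kato's criterion [15] and the upper bounds of Vasseur and Yang [23]. Sha, Wang and Xie [22] proved existence at arbitrary flux in smooth channels with slip. We know of no earlier viscosity-independent lower bound on the steady drag of a fixed impermeable obstacle.

We use several classical ideas. The function $\gamma_k$ in Section 4 is Amick's [1], and the estimate for circular means of the pressure is that of Gilbarg and Weinberger [13]. Level sets of the head were exploited in [17]. The symmetrization for vorticity of one sign is due to Delort and Schochet [8, 21], and related sign properties at a wall appear in [14, 18].

### 1.3 Results on Drag and Dissipation

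We first show that solutions exist and that the edge produces vorticity of only one sign.

**Theorem 1.** *For every $g\in(0,1)$ and $\nu>0$, problem (1) has a solution. Every solution has $\omega>0$ in $\Omega$, and $|H|+\omega\to\infty$ at the edge. As $\partial\Omega$ is traversed from the edge back to the edge with $\Omega$ on the left, $H$ decreases strictly from $+\infty$ to $-\infty$. In particular,*
$$H\ge0\ \text{on the front face},\qquad H\le 0\ \text{on the axis},\qquad H\le-D\ \text{on the rear face}.\tag{3}$$

Our main result is the following.

**Theorem 2.** *There are absolute constants $g_0,\nu_0,c,C>0$ such that, for $0<g\le g_0$ and $0<\nu\le\nu_0$, every solution of (1) satisfies*
$$\frac{c}{g^2}\ \le\ D=\nu\int_\Omega|\nabla\mathbf u|^2\ \le\ \frac{C}{g^2}.\tag{4}$$
*Hence, for fixed $g\le g_0$ and any choice of solutions,*
$$0<\liminf_{\nu\to0}D\le\limsup_{\nu\to0}D<\infty .$$

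*Remark 1.* For a stream of density $\rho$ and speed $V$, (4) says that the pressure loss is comparable to $\rho(V/g)^2$. This is the scaling of the Borda–Carnot law of hydraulics and of Kirchhoff's theory. Extended independently of a third coordinate, the solutions are also unforced three-dimensional flows through a grid of strips.

*Remark 2.* We do not settle the problem for a smooth body or for no-slip walls. Slip and the single sharp edge are what give the sign of $\omega$. Some restriction on $g$ is expected, in view of [6, 7]. We neither identify the inviscid limit nor locate the dissipation, which the formal theory places in a wake of length of order $1/\nu$. Theorem 2 concerns the total dissipation, not the local anomaly studied in [20].

### 1.4 Results on the Rotational Wake

Theorem 2 follows from a momentum identity and two estimates that are uniform in viscosity. Write $\mathbf u=-\nabla^\perp\psi$, with $\psi=0$ on the axis and $\psi=1$ on the rest of $\partial\Omega$. Then $\omega=-\Delta\psi$, and $\{\psi>1\}$ is the region of closed streamlines. The first estimate says that a strong eddy requires a large dissipation.

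**Theorem 3.** *There are absolute constants $P_0,\nu_0,C$ such that, for $g\le\frac14$ and $\nu\le\nu_0$, every solution satisfies $\omega\psi^2\le CD$ wherever $\psi\ge P_0$. Moreover,*
$$0\le\psi\le C\,(1+D^{1/3}y^{2/3})\quad\text{in }\Omega.\tag{5}$$

The second estimate replaces the maximum principle for the head, which fails at the edge. Let
$$\Omega_*=\{y>0\}\setminus(\{0\}\times[1,\infty)),\qquad \Omega_\pm=\{\pm x>0,\ 0<y<1\}.$$
These domains describe the gap at scale $g$ and the two halves of the channel. An *inner set* is a compact subset of $\overline{\Omega}_*$ not containing $(0,1)$. An *outer set* is a compact subset of $\overline\Omega_+$ or $\overline\Omega_-$ containing neither $(0,0)$ nor $(0,1)$.

**Theorem 4.** *Let $K$ be an inner set and $K'$ an outer set. For $g$ and $\nu$ below a threshold depending only on $K,K'$, every solution satisfies*
$$\frac1{g^2}\int_{gK}H^++\int_{K'}H^+\le C_{K,K'}\,(D/g)^{2/3},\tag{6}$$
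*where $H^+=\max(H,0)$.*

*Remark 3.* Theorem 3 rests on a quantitative Prandtl–Batchelor principle [4]. If $D$ is too small, a strong eddy has nearly constant vorticity, and such an eddy cannot come to an end. The proofs of Theorems 3 and 4 use Theorem 1 but not Theorem 2.

## 2 Preliminaries

Constants $c,C$ are absolute unless indicated otherwise.

### 2.1 Regularity and balance laws

We use the inequalities of Nečas and Bogovskii, which hold on bounded connected finite unions of Lipschitz domains [12, Ch. III]. They give a pressure that is square integrable on bounded subsets of $\Omega$. With the pressure term included, the weak formulation holds for all tangent $H^1$ fields of bounded support.

Reflection across the flat walls and interior regularity show that $(\mathbf u,p)$ is smooth up to $\partial\Omega\setminus\{z_e\}$, including the two right-angled corners. They also show that $\mathbf u-\mathbf e_x$ and $\nabla p$ tend to zero with all derivatives as $|x|\to\infty$.

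Testing with $\chi(x)\mathbf e_x$ shows that $\int_0^1(p+u_1^2)\,dy$ is constant on each side of the plate. Hence $p_\pm$ exist, and the drag is $p_--p_+$. Testing with $\chi(x)\mathbf u$ gives the second equality in (2). The third follows from $\int\det\nabla\mathbf u=0$, which holds because $u_1=0$ on vertical walls and $u_2=0$ on horizontal ones.

Put $J=\|\nabla\mathbf u\|_2>0$, so that $D=\nu J^2$. For $g\le\frac14$, the Poincaré and trace inequalities on $\Omega\cap\{|z|<2g\}$ give
$$\|\mathbf u\|_{L^2(\Omega\cap\{|z|<2g\})}\le CgJ,\qquad 1=\int_0^gu_1(0,y)\,dy\le CgJ.\tag{7}$$
For $\nu\le1$ it follows that
$$\nu J/g\le C(D/g)^{2/3}.\tag{8}$$

Set $s=\nu\omega$, $w=H-is$ and $L=\mathbf u\cdot\nabla-\nu\Delta$. The momentum equation reads
$$\nabla H=-\omega\nabla\psi+\nabla^\perp s.\tag{9}$$
It implies
$$LH=-\nu\omega^2,\qquad Ls=0,\qquad \omega\,\mathbf u\cdot\nabla H=\nabla H\cdot\nabla s,\qquad|\omega\mathbf u|\le2|\nabla w|.\tag{10}$$
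On the walls, $s=0$ and $\partial_nH=0$.

Let $\mathbf X$ be a smooth field that is constant and parallel to the plate near the edge, and equals $\pm a_\pm\mathbf e_x$ for large $\pm x$. Let $\mathbf S_{\mathbf X}$ be the traceless symmetric part of $\nabla\mathbf X$. Testing the momentum equation with $\mathbf X$ gives
$$
\begin{aligned}
&a_+\big(\tfrac12-D\big)+\tfrac12a_-+\int_{\partial\Omega}\big(\tfrac12|\mathbf u|^2-H\big)\mathbf X\cdot\mathbf n\\
&\qquad=\int_\Omega\mathbf S_{\mathbf X}:\mathbf u\otimes\mathbf u+\int_\Omega H\,\nabla\cdot\mathbf X-\nu\int_\Omega\omega\operatorname{curl}\mathbf X .
\end{aligned}\tag{11}
$$
There is no contribution from the edge, since $\mathbf X$ is tangent there and the weak formulation applies.

### 2.2 Potential flow solution

The function
$$R=Z+\sqrt{Z^2+1},\qquad Z=\frac{\sinh(\pi z/2)}{\sin(\pi g/2)},$$
maps $\Omega$ conformally onto the first quadrant. It sends the axis to the positive real axis, the edge to $i$, and the upstream and downstream ends to $0$ and $\infty$.

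D'Alembert's flow has stream function $\psi_\phi=\frac2\pi\arg R$. Its head is constant, so it has no drag. It is not a solution in our sense, because its velocity grows like $|z-z_e|^{-1/2}$ at the edge. On the axis,
$$\partial_y\psi_\phi=\frac{\cosh(\pi x/2)}{\big(\sinh^2(\pi x/2)+\sin^2(\pi g/2)\big)^{1/2}}\ge\frac cg\qquad\text{for }|x|\le g.\tag{12}$$

### 2.3 Admissible test fields

Call $\mathbf X$ *admissible* if $\nabla\cdot\mathbf X\ge0$ and $\mathbf S=\mathbf S_{\mathbf X}$ satisfies
$$\mathbf S\mathbf n=\eta\,\mathbf n\quad\text{with }\eta\ge0\text{ on the walls.}\tag{13}$$
The source field $z/|z|^2$ is solenoidal away from the origin. It satisfies (13) on any wall contained in a line through the origin. The next lemma explains the role of (13): it gives a one-sided bound on the stress without a bound on the kinetic energy near the wall.

**Lemma 1.** *Let $U_a$ be the disc of radius $a$ centred at $0$, or its upper half. Let $\psi$ be smooth on $\overline U_{4a}$, with $|\psi|\le m$ and $\omega=-\Delta\psi\ge0$, and put $\mathbf u=-\nabla^\perp\psi$. Let $\mathbf S$ be a symmetric traceless Lipschitz matrix field vanishing outside $U_a$, with $|\mathbf S|+a|\nabla\mathbf S|\le1$. For the half-disc, assume that $\psi$ is constant and (13) holds on the flat side. Then*
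$$\int\mathbf S:\mathbf u\otimes\mathbf u\le Cm^2 .$$

*Proof.* By scaling, take $a=1$. For the disc, test $-\Delta\psi=\omega$ against a cutoff $\chi$ and then against $\chi\psi$. This gives $\int_{U_1}|\mathbf u|^2\le Cm^2$.

For the half-disc, use coordinates $(\xi,d)$ with $d>0$, and assume that $\psi=0$ at $d=0$. Testing against $d\chi$ and $d\chi\psi$ gives
$$\int_{U_3}d\,\omega\le Cm,\qquad\int_{U_3}d\,|\mathbf u|^2\le Cm^2.\tag{14}$$
Let $\eta=(\mathbf n\cdot\mathbf S\mathbf n)^+$ and $\mathbf Y=\eta d\,\mathbf n$. By (13),
$$\mathbf S:\mathbf u\otimes\mathbf u=2\big(\mathbf u\otimes\mathbf u-\tfrac12|\mathbf u|^2\mathbf I\big):\nabla\mathbf Y+O(d|\mathbf u|^2).$$
The tensor in parentheses has divergence $\omega\nabla\psi$. It therefore suffices to prove that $\int\omega\,\mathbf Y\cdot\nabla\psi\ge-Cm^2$.

The Green function of the half-plane is
$$\mathcal G=\frac1{4\pi}\log\frac{\varrho_*^2}{\varrho^2}\ge\frac{dd'}{\pi\varrho_*^2},$$
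where $\varrho^2=(\xi-\xi')^2+(d-d')^2$ and $\varrho_*^2=\varrho^2+4dd'$. Let $v_j$ be the Green potential of $\omega1_{U_j}$. By (14), $\|v_3\|_{L^1(U_3)}\le Cm$. The function $\psi-v_3$ is harmonic in $U_3$ and vanishes at $d=0$, so it is bounded by $Cm$ on $U_2$. Thus $0\le v_2\le v_3\le Cm$ on $U_2$, and $|\nabla(\psi-v_2)|\le Cm$ on $U_1$. By (14), the contribution of $\psi-v_2$ is $O(m^2)$.

For $v_2$ we symmetrize:
$$\int\omega\,\mathbf Y\cdot\nabla v_2=\frac1{2\pi}\iint_{U_2\times U_2}\frac{dd'}{\varrho^2\varrho_*^2}\Big[(\eta+\eta')(\xi-\xi')^2-(\eta-\eta')(d^2-d'^2)\Big]\omega\omega' .$$
Primes denote values at the second point. Since $\eta$ is nonnegative and Lipschitz, the bracket is at least $-C\varrho^2(d+d')$. The integral is therefore at least
$$-C\iint(d+d')\,\mathcal G\,\omega\omega'=-2C\int_{U_2}d\,\omega\,v_2\ge-Cm^2.\qquad\square$$

**Lemma 2.** *Let $\mathcal O$ be $\Omega_*$, $\Omega_\pm$ or a quadrant. Let $W\subset\overline{\mathcal O}$ be connected and relatively open, containing no corner or edge, and let $K\subset W$ be compact. Let $\mathbf X^0$ be smooth on $W$, and admissible and solenoidal on $W\setminus K$. Suppose that $\int_W\nabla\cdot\mathbf X^0>0$. Then there is a smooth $\mathbf Y$, compactly supported in $W$ and zero on $\partial\mathcal O$, such that $\mathbf X^0+\mathbf Y$ is admissible on $W$ and has positive divergence on $K$.*

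*Proof.* On $W\cap\partial\mathcal O$, let $\boldsymbol\tau$ be a unit tangent and $\sigma=2\boldsymbol\tau\cdot\mathbf S_{\mathbf X^0}\mathbf n$. Choose $0\le\mu\in C_c^\infty(W\cap\partial\mathcal O)$ equal to $1$ near $K\cap\partial\mathcal O$. Let $d$ be the distance to the wall and $\chi$ a cutoff of small support, equal to $1$ near $0$. Set
$$\mathbf Y_1=d\,\chi(d)\,(\lambda\mu\,\mathbf n-\sigma\boldsymbol\tau).$$
For large $\lambda$, the field $\mathbf X^0+\mathbf Y_1$ satisfies (13). Its divergence $f$ is then nonnegative near $\partial\mathcal O$ and positive near $K\cap\partial\mathcal O$. Also, $f$ has compact support in $W$ and positive integral.

Choose $\beta\in C_c^\infty(W\cap\mathcal O)$ with $0\le\beta\le1$, $\beta=1$ on $\{f<0\}$ and $\int\beta f>0$. Choose $0\le f_0\in C_c^\infty(W\cap\mathcal O)$ with $\int f_0=\int\beta f$, positive at those points of $K$ where $(1-\beta)f=0$. By Bogovskii's theorem there is $\mathbf Y_2\in C_c^\infty(W\cap\mathcal O)$ with divergence $f_0-\beta f$. Take $\mathbf Y=\mathbf Y_1+\mathbf Y_2$. Then $\nabla\cdot(\mathbf X^0+\mathbf Y)=(1-\beta)f+f_0$. $\square$

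## 3 Proof of Theorems 1–2

### 3.1 Proof of Theorem 1

*Existence.* We use a flux carrier of Hopf type; compare [22]. Given $\epsilon>0$, choose a smooth $\vartheta(y)$ with $\vartheta(0)=0$, $\vartheta=1$ for $y\ge g/2$, and $0\le\vartheta'\le\epsilon/y$. Let $\chi(x)$ be a cutoff equal to $1$ near $0$. Put
$$\mathbf A=-\nabla^\perp\big(\chi\vartheta+(1-\chi)y\big).$$
This field is solenoidal, tangent, and equal to $\mathbf e_x$ for large $|x|$.

A field $\mathbf v\in\mathcal V$ has zero flux, so $\|\mathbf v\|_2+\|v_2/y\|_2\le C\|\nabla\mathbf v\|_2$. Integration by parts gives
$$\int(\mathbf v\cdot\nabla\mathbf v)\cdot\mathbf A=\int\chi\vartheta'v_2\,\partial_yv_1+\int\chi'\Big[\big(1-\tfrac12\vartheta'\big)v_1^2-(\vartheta-y)\,\mathbf v\cdot\nabla v_2\Big].$$
Choose first $\epsilon$ and then $\|\chi'\|_\infty$ so small that this is at most $\frac\nu2\|\nabla\mathbf v\|_2^2$. The energy identity for $\mathbf v=\mathbf u-\mathbf A$ is
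$$\nu\|\nabla\mathbf v\|_2^2=\int(\mathbf v\cdot\nabla\mathbf v)\cdot\mathbf A-\int(\mathbf A\cdot\nabla\mathbf A)\cdot\mathbf v-\nu\int\nabla\mathbf A:\nabla\mathbf v .$$
It bounds the Galerkin approximations in $\mathcal V$. Brouwer's theorem and local compactness then give a solution.

*Sign of the vorticity.* By (9), $\bar\partial w=-\omega\,\bar\partial\psi$. For every real $t$ we therefore have
$$|\bar\partial(w-t)|\le\frac{|\mathbf u|}{2\nu}\,|w-t|.$$
Transfer $w$ to the upper half-plane by $\zeta=R^2$, which sends the edge to $-1$. Since $w$ is real on the boundary, it extends by $w(\bar\zeta)=\overline{w(\zeta)}$.

The inequality persists with a coefficient in $L^3_{\rm loc}(\mathbb C\setminus\{0\})$. Indeed, $\mathbf u$ remains locally $H^1$, while $|dz/d\zeta|$ vanishes linearly at $-1$ and has inverse square-root singularities at the two corners.

We apply the similarity principle [24]. It states that a continuous $W^{1,2}_{\rm loc}$ function on a disc or punctured disc, satisfying $|\bar\partial f|\le b|f|$ with $b\in L^3$, has the form $f=e^\sigma\Phi$. Here $\Phi$ is holomorphic on the same set, and $\sigma$ is continuous on the full disc. Since $w$ is not constant, the zeros of $w-t$ in $\mathbb C\setminus\{0\}$ are isolated and have positive index.

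Near the edge, $w\in L^2(dx\,dy)$, so that $\int|\zeta+1|^2|\Phi|^2<\infty$. Thus $\Phi$ has at worst a simple pole at $-1$. It follows that $w$ is a continuous map of the Riemann sphere to itself, with $w(0)=0$ and $w(\infty)=-D$. Its degree is $1$ if the pole is present and $0$ otherwise.

The value $-D/2$ is attained on the axis. Hence the degree is $1$, and $|w|\to\infty$ at the edge. Each real $t\ne0,-D$ then has exactly one preimage. By symmetry, that preimage lies on the real line.

Consequently $\omega$ can vanish in $\Omega$ only on the discrete set where $w\in\{0,-D\}$. So $\omega$ has one sign, and it has no zeros by the strong maximum principle.

Along the positively oriented boundary, (9) gives $\partial_\tau H=-\nu\,\partial_n\omega$. Since $H$ passes from $0$ to $-D$ along the axis, $\omega$ is positive. Hopf's lemma gives the strict monotonicity. The limits at the edge are $\pm\infty$ because $|w|\to\infty$. $\square$

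### 3.2 Proof of Theorem 2

We use Theorems 3 and 4, which are proved in Section 4. The test fields in (11) will enter through the boundary near the gap, spread like the source field, and leave through the ends of the channel. We build them from three fixed fields, independent of $g$ and $\nu$.

**(a)** In $\Omega_\pm$, start from $\chi_1(|z|)\,z/|z|^2\pm2\chi_2(x)\mathbf e_x$. Here $\chi_1=1$ on $[0,\frac14]$ and $\chi_1=0$ beyond $\frac12$, while $\chi_2=0$ for $|x|\le1$ and $\chi_2=1$ for $|x|\ge2$. Away from the origin, the total divergence is $2-\pi/2>0$. Lemma 2 gives an admissible tangent field $\mathbf X_\pm$. It equals $z/|z|^2$ for $|z|\le\frac18$, vanishes near $(0,1)$, and equals $\pm2\mathbf e_x$ far away.

**(b)** In each upper quadrant, start from $\chi(|z|)\mathbf e_y+(1-\chi(|z|))\,z/|z|^2$. Here $0\le\chi\le1$, $\chi=1$ on $[0,\frac12]$ and $\chi=0$ beyond $1$. The total divergence is $\pi/2-\int_0^1\chi>0$. Lemma 2, applied in each quadrant, gives an admissible field $\mathbf X_b$ equal to $\mathbf e_y$ for $|z|\le\frac14$ and to $z/|z|^2$ for $|z|\ge2$. It is tangent to $x=0$, and $\mathbf X_b\cdot\mathbf n\ge0$ on the axis.

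**(c)** In $\Omega_*$, start from $(1-\chi(|z|/4))\,z/|z|^2$ for $x<0$ and $b\,\mathbf e_x$ for $x>0$. Here $b\ge0$ is smooth and supported near $(0,3)$, with $\int b(0,y)\,dy=1$. The total divergence is $\pi/2-1>0$. Lemma 2 gives an admissible field $\mathbf X_c$ vanishing near the edge. For $|z|\ge5$ it equals $z/|z|^2$ on the left and $0$ on the right. It is tangent, except for a nonnegative inflow of total flux $1$ through the rear face.

Let $A\ge16$ be a constant to be chosen, and assume $Ag\le\frac1{40}$. Joining these fields where they equal the source field, we obtain two test fields on $\Omega$:

- $\mathbf X_{\rm I}$ equals $\ell^{-1}\mathbf X_b(z/\ell)$ near the gap, with $\ell=Ag$, and continues as $\mathbf X_\pm$ on the two sides.
- $\mathbf X_{\rm II}$ equals $\ell^{-1}\mathbf X_c(z/\ell)$ near the gap, with $\ell=g$, and continues as $\mathbf X_-$ upstream and as $0$ downstream.

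We bound the right side of (11) for either field $\mathbf X$.

Cover the support of $\mathbf S_{\mathbf X}$ by discs and half-discs as in Lemma 1. Their radii can be taken comparable to the numbers $\rho_j=2^j\ell\le1$, $j\geq0$, with boundedly many for each $j$. On the fourfold enlargements, $y\le C\rho_j$ and $|\mathbf S_{\mathbf X}|+\rho_j|\nabla\mathbf S_{\mathbf X}|\le C\rho_j^{-2}$. None of these constants depends on $A$.

A nonnegative partition of unity preserves (13). Lemma 1 and (5) therefore give
$$\int\mathbf S_{\mathbf X}:\mathbf u\otimes\mathbf u\le C\sum_j\rho_j^{-2}\big(1+D^{1/3}\rho_j^{2/3}\big)^2\le C\ell^{-2}+C(D/g)^{2/3}.$$

The divergence of $\mathbf X$ is nonnegative. It is bounded by $Cg^{-2}$ on a set $gK$, where $K$ is an inner set depending only on $A$. It is bounded by $C$ on two fixed outer sets, and vanishes elsewhere. By Theorem 4,
$$\int H\,\nabla\cdot\mathbf X\le C_A(D/g)^{2/3}.$$

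Finally, $\|\operatorname{curl}\mathbf X\|_2\le C/g$, so (8) bounds the viscous term by $C(D/g)^{2/3}$. For $g,\nu$ below a threshold depending only on $A$, the left side of (11) is thus at most
$$C\ell^{-2}+C_A(D/g)^{2/3}.\tag{15}$$
Put $\widehat D=g^2D$, and note that $g^2(D/g)^{2/3}=\widehat D^{2/3}$.

*Lower bound.* Take $\mathbf X_{\rm I}$, for which $a_\pm=2$. Since $\psi$ is superharmonic, $\psi\ge\psi_\phi$. By (12), $u_1\ge c/g$ on the axis for $|x|\le g$, where $\mathbf X_{\rm I}\cdot\mathbf n=1/(Ag)$. By (3), the left side of (11) is at least $c/(Ag^2)-2D$. Hence
$$\frac cA-\frac C{A^2}\le2\widehat D+C_A\widehat D^{2/3}.$$
Fix $A$ so large that the left side is positive. Then $\widehat D$ is bounded below by a positive absolute constant. This choice of $A$ also fixes $g_0$ and $\nu_0$.

*Upper bound.* Take $\mathbf X_{\rm II}$, for which $a_+=0$ and $a_-=2$. Since $H\le-D$ on the rear face, the left side of (11) is at least $D$. Thus (15) gives $\widehat D\le C+C\widehat D^{2/3}$, and so $\widehat D\le C$. $\square$

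## 4 Proof of Theorems 3–4

### 4.1 Estimates for the head and the vorticity

Let $B_a=\Omega\cap\{|z-z_e|<a\}$ and $r=\nu/J$. By (7), $r\le C\nu g$. We assume throughout that $g\le\frac14$ and that $\nu$ is small enough for $r\le g/16$.

**Lemma 3.** *We have*
$$\|\mathbf u\|_{L^2(B_{4r})}\le CrJ,\qquad\|\mathbf u\|_{L^4(B_{4r})}\le Cr^{1/2}J,\qquad\|w\|_{L^2(B_{4r})}\le CrJ^2,$$
*and $|\psi-1|\le C\nu$ on $B_{4r}$.*

*Proof.* Use polar coordinates $(\rho,\theta)$ about the edge, with the two faces at $\theta=0$ and $2\pi$. Fix $0\le\mu\in C_c^\infty(1,2)$ of integral $1$. For $r\le a\le g/4$, let
$$\langle f\rangle_a=\frac1{2\pi}\iint f(at,\theta)\,\mu(t)\,dt\,d\theta,\qquad q_a=\langle|\mathbf u|^2\rangle_a^{1/2}.$$
By the Poincaré–Sobolev inequality, $\|\mathbf u\|_{L^k(B_{4a})}\le Ca^{2/k}(q_a+J)$ for $k=2,4$.

Equation (9) gives $\partial_\theta H=-\omega\,\partial_\theta\psi+\nu\rho\,\partial_\rho\omega$. Integrate in $\theta$ from either face, average, and integrate the last term by parts in $\rho$. The head is nonnegative on one face and negative on the other. Since $\nu/a\le J$, we obtain
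$$|\langle H\rangle_a|\le CJ(q_a+J).\tag{16}$$

As in [13], the radial momentum equation and the conditions $u_1=\omega=0$ on the faces give
$$\frac d{d\rho}\int p\,d\theta=\frac2\rho\int u_1\,\partial_\theta u_2\,d\theta .$$
By Wirtinger's inequality, $|\langle p\rangle_r-\langle p\rangle_{g/4}|\le CJ^2$. By (7), $q_{g/4}\le CJ$, so (16) gives $|\langle p\rangle_{g/4}|\le CJ^2$. Hence $|\langle p\rangle_r|\le CJ^2$. Now (16) at $a=r$ yields $q_r^2\le CJ(q_r+J)$, that is, $q_r\le CJ$.

This proves the velocity bounds. Nečas' inequality gives
$$\|p-\langle p\rangle_r\|_{L^2(B_{4r})}\le C\big(\nu J+\|\mathbf u\|^2_{L^4(B_{4r})}\big)\le CrJ^2,$$
and the bound on $w$ follows. Morrey's inequality gives the bound on $\psi$. $\square$

**Lemma 4.** *For $t\in\mathbb R$ and $\Lambda>0$,*
$$\nu\int_{\{|H-t|\le\Lambda\}\setminus B_{2r}}|\nabla H|^2\le CD\Lambda,\qquad\nu\int_{\{|w|\le\Lambda\}\setminus B_{2r}}|\nabla w|^2\le CD\Lambda .$$

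*Proof.* Let $\Phi(H,s)$ be smooth, convex, $1$-Lipschitz and even in $s$, with $\Phi(0,0)=0$. Then $\partial_n\Phi=0$ on the walls. By (10),
$$L\Phi=-\nu\Phi_H\omega^2-\nu Q,\qquad Q=\sum_j\Phi''\big(\partial_j(H,s),\partial_j(H,s)\big)\ge0 .$$
Let $\kappa$ be a radial cutoff, equal to $0$ on $B_r$ and to $1$ outside $B_{2r}$. Integration over $\Omega$ gives
$$\nu\int\kappa Q\le D+|\Phi(-D,0)|+\int|w|\,\big|\mathbf u\cdot\nabla\kappa+\nu\Delta\kappa\big| .$$
By Lemma 3, the last term is at most $CrJ^3=CD$. Now take $\Phi$ to be $(\Lambda^2+(H-t)^2)^{1/2}$ or $(\Lambda^2+H^2+s^2)^{1/2}$, minus its value at the origin. $\square$

For real $k$ put $\gamma_k=H+(\psi-k)\omega$. By (9),
$$\nabla\gamma_k=(\psi-k)\nabla\omega+\nu\nabla^\perp\omega.\tag{17}$$

**Lemma 5.** *For bounded intervals $I\subset\mathbb R$ and $I'\subset(0,\infty)$,*
$$\nu\int_{\{\gamma_k\in I,\ \omega\in I'\}}|\nabla\omega|^2=|I|\,|I'| .$$

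*Proof.* By Theorem 1, $(\gamma_k,\omega)$ maps $\Omega$ into the upper half-plane. Compactify $\Omega$ to a closed disc. Since $\psi$ is bounded, the map extends continuously, with value $\infty$ at the edge. Its boundary values are those of $H$, which traverse $\mathbb R\cup\{\infty\}$ exactly once. The map therefore has degree $\pm1$. By (17) its Jacobian is $-\nu|\nabla\omega|^2$, and the change-of-variables formula gives the result. $\square$

### 4.2 Proof of Theorem 3

For small $\nu$, the set $\{\psi\ge2\}$ is a compact subset of $\Omega\setminus B_{4r}$, by Lemma 3. Let $\alpha\le\frac1{10}$ be an absolute constant to be chosen in Step 3, and put $P_0=2/\alpha$. Fix a point $z_*$ with $P=\psi(z_*)\ge P_0$.

*Step 1: choice of levels.* For $2\le k<P$, let $V_k$ be the component of $\{\psi>k\}$ containing $z_*$, and let $M(k)=\max_{\overline V_k}\omega$. Choose $t_0\in(0,P-2)$ at which $t^2M(2+t)$ is at least half its supremum. Put
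$$\omega_0=M(2+t_0),\qquad\delta=\alpha t_0,\qquad k_0=2+\delta,$$
and let $z_0\in\overline V_{2+t_0}$ satisfy $\omega(z_0)=\omega_0$. Then
$$t_0^2\omega_0\ge\tfrac12(P-2)^2\omega(z_*),\qquad \omega\le2\alpha^{-2}\omega_0\ \text{ on }V_{k_0}.\tag{18}$$

Suppose that $D\le\epsilon^2\delta^2\omega_0$, with $\epsilon$ small depending only on $\alpha$. We shall reach a contradiction. By (18), this proves $\omega(z_*)P^2\le CD$.

*Step 2: the vorticity is nearly constant.* Let $\Lambda=\delta\omega_0$, and let $I$ be the interval of radius $4\Lambda$ about $\gamma_{k_0}(z_0)$. Set
$$E=\{z\in V_{k_0}:\ \psi<k_0+3\delta,\ \ \omega\ge\omega_0/4,\ \ H\in I\}.$$
On $E$ we have $\omega\le C_\alpha\omega_0$ and $|\gamma_{k_0}-\gamma_{k_0}(z_0)|\le C_\alpha\Lambda$. By (10) and Lemmas 4 and 5,
$$\int_E|\mathbf u\cdot\nabla H|\le\frac{4\nu}{\omega_0}\int_E|\nabla H||\nabla\omega|\le\frac{C_\alpha}{\omega_0}(D\Lambda)^{1/2}(\Lambda\omega_0)^{1/2}\le C_\alpha\epsilon\,\delta\Lambda .$$
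By the coarea formula, the left side equals $\int dk\int_{E\cap\{\psi=k\}}|\partial_\tau H|$. We can therefore choose regular values
$$k_1\in(k_0,k_0+\delta),\qquad k_2\in(k_0+2\delta,k_0+3\delta)$$
of $\psi$ such that each set $H(E\cap\{\psi=k_j\})$ has measure at most $\beta=C_\alpha\epsilon\Lambda$. Take $\epsilon$ so small that $\beta\le\Lambda/4$.

Let $W$ be the component of $V_{k_2}\cap\{\omega>\omega_0/4\}$ containing $z_0$. Let $t\in I$ be a regular value of $\gamma_{k_j}$ attained in $W$. By (17), $\omega$ is strictly monotone along the level curve $\gamma_{k_j}=t$, at a rate bounded below on compact sets.

Followed in the direction of increasing $\omega$, this curve must leave $V_{k_j}$. At the exit point, $\psi=k_j$, $H=t$ and $\omega>\omega_0/4$. Hence $t\in H(E\cap\{\psi=k_j\})$.

By Sard's theorem, the interval $\gamma_{k_j}(W)$ meets $I$ in a set of measure at most $\beta$. It also contains $\gamma_{k_j}(z_0)$, which is within $3\Lambda$ of the centre of $I$. Its length is therefore at most $\beta$.

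Since $\gamma_{k_1}-\gamma_{k_2}=(k_2-k_1)\omega$, we get $|\omega-\omega_0|\le2\beta/\delta\le\omega_0/2$ on $W$. Thus $W$ is closed in $V:=V_{k_2}$, so that $W=V$ and
$$\tfrac12\omega_0\le\omega\le\tfrac32\omega_0\quad\text{on }V.\tag{19}$$

*Step 3: the eddy cannot end.* We have $k_2\le2+4\alpha P\le5\alpha P\le P/2$. The domain $V$ is bounded, and it is simply connected by the minimum principle for $\psi$. Let $\lambda$ be its inradius.

On a simply connected plane domain of inradius $\lambda$, the solution of $-\Delta v=1$ with zero boundary values is at most $C\lambda^2$, with $C$ absolute [2]. With (19), this gives $P/2\le C\omega_0\lambda^2$.

Suppose that a disc of radius $\lambda$ lies in $\Omega$, and that the concentric closed disc of radius $\lambda/2$ lies in $V$. Since $\psi\ge0$ and $\omega\ge0$ everywhere, comparison with a radial function gives
$$\psi\ge\frac{\log2}{16}\,\omega_0\lambda^2\ge c_1P\quad\text{on the smaller disc},\tag{20}$$
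where $c_1$ does not depend on $\alpha$. Fix $\alpha$ with $5\alpha<c_1$, so that $c_1P>k_2$.

Start from a disc of radius $\lambda$ inscribed in $V$, and translate it horizontally away from the line $x=0$. It stays in $\Omega$. The set of translations for which the smaller closed disc lies in $V$ is open, and by (20) it is also closed. Hence $V$ is unbounded, a contradiction.

*Step 4: the bound on $\psi$.* Let $\Psi=P_0+ND^{1/3}y^{2/3}$. If $\psi-\Psi$ is positive somewhere, it has a positive interior maximum. At that point,
$$\tfrac29ND^{1/3}y^{-4/3}=-\Delta\Psi\le\omega\le\frac{CD}{\psi^2}\le CN^{-2}D^{1/3}y^{-4/3}.$$
This is impossible when $N$ is a large absolute constant, which proves (5). $\square$

### 4.3 Proof of Theorem 4

Let $\Lambda=(D/g)^{2/3}$ and $\mathcal E=D\Lambda^{-1/2}+\nu J$. By (8), $\mathcal E\le Cg\Lambda$. Choose a smooth nondecreasing $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
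$$F=(H^+)^{1/2}\,\chi\Big(\frac H{\sqrt{\Lambda^2+s^2}}\Big).$$
As a function of $(H,s)$, $F$ is smooth, even in $s$, and supported where $|w|\ge\Lambda$. It satisfies
$$0\le F\le|w|^{1/2},\quad0\le F_H\le C|w|^{-1/2},\quad|F''|\le C|w|^{-3/2},\quad|F_s|\le Cs|w|^{-3/2}.$$
As a function on $\Omega$, it vanishes on the axis and for large $|x|$, and $\partial_nF=0$ on the walls.

Summing Lemma 4 over dyadic values of $|w|$ gives
$$\mathcal I:=\nu\int_{\{|w|\ge\Lambda\}\setminus B_{2r}}|w|^{-3/2}|\nabla w|^2\le CD\Lambda^{-1/2}.\tag{21}$$

Our weights come from the potential flow:
$$h=\varphi+i\phi=\frac1{R+i}.$$
The function $h$ maps $\Omega$ conformally onto a fixed half-disc. We have $\varphi>0$ in $\Omega$, and $\varphi=\partial_n\phi=0$ on $\Sigma\cup\{y=1\}$. The Cauchy–Riemann equations give $\nabla\psi\cdot\nabla\varphi=-\mathbf u\cdot\nabla\phi$.

In the half-disc, $u_2$ vanishes on the circular arc, and $u_1$ vanishes on a segment independent of $g\le\frac14$. Poincaré's inequality and conformal invariance therefore give $\int|\mathbf u|^2|h'|^2\le CJ^2$.

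Let $\kappa$ be a radial cutoff, equal to $0$ on $B_{2r}$ and to $1$ outside $B_{4r}$. On the support of $\nabla\kappa$ we have $|h'|\le C/r$. Lemma 3 gives $\|F\|_{L^2(B_{4r})}\le C\nu$ and $\big\||\mathbf u||\nabla\kappa|\big\|_2\le CJ$.

*Step 1: the flux of fluid with high head is small.* By (10) and (21), $\int\kappa|LF|\le C\mathcal E$. Test $LF$ against $\kappa\phi$. All boundary terms vanish, so
$$\int\kappa F\,\mathbf u\cdot\nabla\phi=-\int\kappa\phi\,LF-\int F\big(\phi\,\mathbf u\cdot\nabla\kappa+\nu\Delta(\kappa\phi)\big).$$
The last integrand is supported in $B_{4r}$, and its integral is $O(\nu J)$. It follows that
$$\Big|\int F\,\nabla\psi\cdot\nabla(\kappa\varphi)\Big|\le C\mathcal E.\tag{22}$$

*Step 2: use of the sign of $\omega$.* By (9),
$$-\nabla\cdot(F\nabla\psi)=\omega\big(F+F_H|\mathbf u|^2\big)-F_H\,\mathbf u\cdot\nabla s-F_s\nabla s\cdot\nabla\psi .$$
Test this identity against $\kappa\varphi$. There are no boundary terms, because $F\varphi=0$ on $\partial\Omega$, and (22) controls the left side.

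By (10), $s|\mathbf u|\le2\nu|\nabla w|$. The last term therefore contributes $O(\mathcal I)$. For the middle term,
$$\Big|\int\kappa\varphi F_H\,\mathbf u\cdot\nabla s\Big|=\Big|\int s\,\mathbf u\cdot\nabla(\kappa\varphi F_H)\Big|\le C\mathcal I+C\Lambda^{-1/2}\nu J\,\big\||\mathbf u||\nabla(\kappa\varphi)|\big\|_2\le C\mathcal E .$$
We conclude that
$$\int\kappa\varphi\,\omega\big(F+F_H|\mathbf u|^2\big)\le C\mathcal E.\tag{23}$$

*Step 3: recovery of the head.* For each of the sets $K,K'$ we construct a field $\mathbf Y$. In $\Omega_*$ or $\Omega_\pm$, take a smooth field supported near a point of the axis other than the origin, with positive outward flux. Apply Lemma 2 to the union of its support and the given set, and multiply by a constant. This gives a compactly supported field $\mathbf Y_0$ whose divergence is nonnegative, and at least $1$ on the given set. It vanishes near the edge and corners, and on all walls other than the axis.

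Put $\mathbf Y=g^{-1}\mathbf Y_0(z/g)$ in the inner case and $\mathbf Y=\mathbf Y_0$ in the outer case. As $g\to0$,
$$\varphi(gz)\to\operatorname{Re}\frac1{z+\sqrt{z^2+1}+i},\qquad\frac{\varphi(z)}g\to\frac\pi4\Big|\operatorname{Re}\frac1{\sinh(\pi z/2)}\Big|,$$
in $C^1$ on inner and outer sets respectively. On those sets the limits are positive, except on the plate and the upper wall, where they vanish with nonzero normal derivative. Since $\varphi$ itself vanishes there, in both cases and for small $g$ we have
$$|\mathbf Y|\le C\varphi/g,\qquad\|\nabla\mathbf Y\|_2\le C/g,\qquad\int\nabla\cdot\mathbf Y\le C.$$
For small $\nu$, also $\kappa=1$ on the support of $\mathbf Y$. Constants now depend on $K,K'$.

Let $G=F^2$. Integrate by parts twice, using (9), $G=0$ on the axis, and $s=0$ on $\partial\Omega$. This gives
$$\int G\,\nabla\cdot\mathbf Y=\int G_H\,\omega\,\mathbf Y\cdot\nabla\psi+\int s\operatorname{curl}(G_H\mathbf Y)-\int G_s\,\mathbf Y\cdot\nabla s .$$
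Since $FF_H\le C$, we have
$$G_H|\mathbf u|\le C(FF_H)^{1/2}|\mathbf u|\le C\big(F+F_H|\mathbf u|^2\big).$$
By (23), the first term is at most $C\mathcal E/g$.

For the other two terms, use $|G_H|\le C$, $|G''|\le C/|w|$ and $|G_s|\le Cs/|w|$. Their sum is at most
$$\frac Cg\Big(\nu J+\int_{\{|w|\ge\Lambda\}\setminus B_{2r}}\frac{s|\nabla w|}{|w|}\Big)\le\frac Cg\Big(\nu J+\big(D\Lambda^{-1/2}\big)^{1/2}\mathcal I^{1/2}\Big)\le\frac{C\mathcal E}g .$$
Finally, $H^+\le G+2\Lambda+2s$. Hence
$$\int H^+\,\nabla\cdot\mathbf Y\le C\big(\Lambda+\mathcal E/g\big)\le C\Lambda .$$
This proves (6), and completes the proof of Theorem 2. $\square$
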